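\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{proposition*}{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Coset decision trees and the idempotent theorem]{A near-quadratic exponent for coset decision trees and the idempotent theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}\label{sec.intro}

We prove one decomposition theorem, which has consequences in three subjects:
\begin{itemize}
\item in complexity theory, a Boolean function of algebra norm at most $M$ on a finite group has a coset decision tree with $\exp(O(M^2\log 2M))$ leaves;
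\item in harmonic analysis, the bound in the quantitative idempotent theorem for finite groups falls from $\exp(O(M^4))$ to $\exp(O(M^2\log 2M))$;
\item in additive combinatorics, the Littlewood problem modulo a prime has a lower bound with exponent $\frac12-o(1)$ for sets of every size.
\end{itemize}
We take these in turn. The method is described in \S\ref{sec.over}.

Throughout, $G$ is a finite group, $M\geq 1$, and implied constants are absolute. The \textbf{algebra norm} $\|f\|_{A(G)}$ of $f:G\to\R$ is $|G|^{-1}$ times the sum of the singular values of the matrix $(f(xy^{-1}))_{x,y\in G}$. For abelian $G$ this is the $\ell_1$-norm of the Fourier transform, also called the spectral norm. The indicator function of a coset of a subgroup has algebra norm $1$.

A \textbf{coset decision tree} is a rooted binary tree with a coset of a subgroup of $G$ at each internal vertex and a value in $\{0,1\}$ at each leaf. An input $x\in G$ travels down from the root, turning at each vertex according to whether it lies in the coset there, and the output is the value at the leaf it reaches. These trees extend the parity decision trees studied in connection with the spectral norm in \cite{KM,STV}. They were introduced by Sanders \cite{San21}, who showed that a Boolean function of algebra norm at most $M$ is computed by one with $\exp(\exp(\exp(O(M^2))))$ leaves. His construction of the tree, applied to Theorem \ref{thm.car} below, gives $\exp(O(M^6))$ leaves. We prove the following.

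\begin{theorem}\label{thm.tree}
Suppose that $f:G\to\{0,1\}$ has $\|f\|_{A(G)}\leq M$. Then $f$ is computed by a coset decision tree with at most $\exp(O(M^2\log 2M))$ leaves.
\end{theorem}

Behind this lies the idempotent theorem of Cohen \cite{Coh} and Host \cite{Hos}, by which an integer-valued function in the Fourier--Stieltjes algebra of a locally compact group is a finite signed sum of indicator functions of cosets. On a finite group the content lies in bounding the number of cosets in terms of the norm $M$. Green and Sanders \cite{GS1,GS2} obtained doubly exponential bounds for abelian groups. Sanders improved these to $\exp(M^{4+o(1)})$ in \cite{San20}, and to $\exp(M^{3+o(1)})$ for Boolean functions on $\F_2^n$ in \cite{San19}. For general finite groups he gave a tower-type bound in \cite{San11} and a triply exponential one in \cite{San21}.

Recently Beke, Goh, Hatami, Jaffe and Naylor \cite{BGHJN} characterised the idempotent Schur multipliers, and Carenini used their key lemma to obtain the best bound for general finite groups of which we are aware.

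\begin{theorem}[Carenini; see {\cite[Theorem 4.1]{BGHJN}}]\label{thm.car}
Suppose that $f:G\to\Z$ has $\|f\|_{A(G)}\leq M$. Then $f$ is a signed sum of $\exp(O(M^4))$ indicator functions of left cosets of at most $4M^2$ subgroups.
\end{theorem}

Our main result halves the exponent, up to a logarithm, and it bounds the product of the numbers of cosets used rather than their sum.

\begin{theorem}\label{thm.main}
Suppose that $f:G\to\Z$ has $\|f\|_{A(G)}\leq M$. Then there are $L\leq\lceil M^2\rceil$, subgroups $H_1,\dots,H_L\leq G$, and functions $z^{(j)}:G/H_j\to\Z$ such that
\begin{equation*}
f=\sum_{j=1}^L\sum_{W\in G/H_j}z^{(j)}_W1_W
\quad\text{and}\quad
\prod_{j=1}^L\left(1+\|z^{(j)}\|_{\ell_1(G/H_j)}\right)\leq\exp(O(M^2\log 2M)).
\end{equation*}
In particular, $f$ is a signed sum of $\exp(O(M^2\log 2M))$ indicator functions of cosets.
\end{theorem}

This also improves the bounds quoted above for finite abelian groups and for $\F_2^n$. The order of $L$ is best possible, by an example of Naylor reported in the revised version of \cite{San21}.

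When $G$ has prime order, Theorem \ref{thm.main} gives the following.

\begin{corollary}\label{cor.lg}
Suppose that $p$ is prime and $A\subset\Z/p\Z$ has $3\leq|A|\leq p/2$. Then
\begin{equation*}
\|1_A\|_{A(\Z/p\Z)}=\Omega\left(\left(\frac{\log|A|}{\log\log|A|}\right)^{1/2}\right).
\end{equation*}
\end{corollary}

For sets of density bounded away from zero this is the Littlewood--Gowers problem, for which Sanders \cite{San07}, improving on Green and Konyagin \cite{GK}, obtained $\Omega((\log p)^{1/2}(\log\log p)^{-3/2})$. For sets of arbitrary size, the bound $(\log|A|)^{1/3-o(1)}$ follows from \cite[\S4]{San26}. For very small sets Konyagin and Shkredov \cite{KS} proved the optimal bound $\Omega(\log|A|)$.

We do not know whether the exponent $2$ can be lowered. Intervals in $\Z/p\Z$ show that the bounds in Theorems \ref{thm.tree} and \ref{thm.main} must be at least $\exp(\Omega(M))$, and any exponent below $2$ would improve the exponent $\frac12$ in the Littlewood--Gowers problem. Our proof also needs $f$ to be exactly integer-valued, whereas those in \cite{San21} and \cite{BGHJN} tolerate a uniform error of $\exp(-O(M^2))$. We make no claim about that version, or about general Schur multipliers.

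\section{Notation and basic facts}\label{sec.not}

All functions are real-valued. The norms $\|\cdot\|_p$ and the inner product are taken with respect to counting measure, and we abbreviate $\|\cdot\|_{A(G)}$ to $\|\cdot\|_A$. We put
\begin{equation*}
f\ast g(x):=\sum_{y\in G}f(xy^{-1})g(y)\quad\text{and}\quad\wt f(x):=f(x^{-1}).
\end{equation*}
For non-empty $S\subset G$ we write $m_S:=|S|^{-1}1_S$. We write $\delta_y:=m_{\{y\}}$, so that $\delta_1$ is the identity for convolution.

The function $f_\Z$ is obtained by rounding each value of $f$ to the nearest integer, with ties rounded down. Note that $|f_\Z|\leq 2|f|$ pointwise. We call $f$ \textbf{$\eta$-almost integer-valued} if $\|f-f_\Z\|_\infty\leq\eta$.

Let $T_f$ be the operator $g\mapsto f\ast g$ on $\ell_2(G)$, which has matrix $(f(xy^{-1}))_{x,y}$. Then $T_{f\ast g}=T_fT_g$, $T_{\wt f}=T_f^*$ and $|G|^{-1}\tr T_f=f(1_G)$, and we identify $f$ with $T_f$. A function of a self-adjoint matrix is a polynomial in that matrix, so powers and spectral projections of self-adjoint functions are again functions on $G$.

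Write $\|f\|_{S_p}$ for the Schatten $p$-norm of $T_f$ with respect to the normalised trace $|G|^{-1}\tr$, and $\|f\|_{\mathrm{op}}$ for its operator norm. Then
\begin{equation*}
\|f\|_{S_1}=\|f\|_A,\quad\|f\|_{S_2}=\|f\|_2,\quad\|f\|_{S_4}^4=\|f\ast\wt f\|_2^2\quad\text{and}\quad\|f\|_{\mathrm{op}}\leq\|f\|_1.
\end{equation*}
H\"older's inequality for Schatten norms gives
\begin{equation}\label{eqn.holder}
\|f\ast g\|_A\leq\|f\|_A\|g\|_{\mathrm{op}}\quad\text{and}\quad\|f\ast g\|_A\leq\|f\|_2\|g\|_2.
\end{equation}
In particular, translation preserves the algebra norm, and convolution on the right by a probability measure does not increase it.

A \textbf{projection} is a function $p$ with $p=\wt p=p\ast p$. If $p$ is a projection then so is $\delta_1-p$, and both have operator norm at most $1$. For $H\leq G$ the function $m_H$ is a projection, and $f\ast m_H(x)$ is the mean of $f$ on $xH$. If $H'\leq H$ then $m_H\ast m_{H'}=m_{H'}\ast m_H=m_H$. For any two subgroups, $m_H\ast m_{H'}=m_{HH'}$, and so
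\begin{equation}\label{eqn.angle}
\|m_H\ast m_{H'}\|_2^2=\frac{|H\cap H'|}{|H||H'|}.
\end{equation}

The next lemma collects some standard consequences of the polar decomposition.

\begin{lemma}\label{lem.fac}
Suppose that $f:G\to\R$. Then there are $a,b:G\to\R$ with $f=a\ast b$, $\|a\|_2=1$ and $\|b\|_2=\|f\|_A$. There are also vectors $u_x,v_y\in\ell_2(G)$ such that
\begin{equation*}
f(xy)=\langle u_x,v_y\rangle,\quad\|u_x\|_2=1\quad\text{and}\quad\|v_y\|_2=\|f\|_A\quad\text{for all }x,y\in G,
\end{equation*}
and $\|f\ast m_{S^{-1}}\|_A\leq\|\E_{y\in S}v_y\|_2$ for every non-empty $S\subset G$. Moreover $\|f\|_\infty\leq\|f\|_A$, and if $H\leq G$ and $x\in G$ then the function $h\mapsto f(xh)$ on $H$ has $A(H)$-norm at most $\|f\|_A$.
\end{lemma}

\begin{proof}
We may assume $f\neq0$. Let $d:=\wt f\ast f$, and put $b_0:=d^{1/4}$ and $a_0:=f\ast d^{-1/4}$, where the negative power is taken to be $0$ on the kernel of $d$. Then $f=a_0\ast b_0$ and $\|a_0\|_2^2=\|b_0\|_2^2=\|f\|_A$. Rescaling gives $a$ and $b$.

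Put $u_x(z):=a(xz)$ and $v_y(z):=b(z^{-1}y)$. The displayed identities follow at once, and they imply $\|f\|_\infty\leq\|f\|_A$. We have $\|b\ast m_{S^{-1}}\|_2=\|\E_{y\in S}v_y\|_2$, so (\ref{eqn.holder}) gives the bound for $f\ast m_{S^{-1}}$. Finally, the matrix $(f(xhk^{-1}))_{h,k\in H}=(\langle u_{xh},v_{k^{-1}}\rangle)_{h,k\in H}$ is a product of two matrices with Hilbert--Schmidt norms $|H|^{1/2}$ and $|H|^{1/2}\|f\|_A$, so its trace norm is at most $|H|\|f\|_A$.
\end{proof}

The following inequality is the corrected form of \cite[Lemma 2.1]{San21}, where the correction is credited to \cite[Lemma 4.2]{BGHJN}.

\begin{lemma}\label{lem.pyth}
Suppose that $p$ is a projection and $f:G\to\R$. Then
\begin{equation*}
\|f\ast p\|_A^2+\|f-f\ast p\|_A^2\leq\|f\|_A^2.
\end{equation*}
\end{lemma}

\begin{proof}
Write $f=a\ast b$ as in Lemma \ref{lem.fac}. By (\ref{eqn.holder}) the left-hand side is at most $\|b\ast p\|_2^2+\|b-b\ast p\|_2^2=\|b\|_2^2$.
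\end{proof}

In a non-abelian group the projections we use need not commute. The last lemma of this section compensates for that. It says that a function with small $\ell_2$-norm cannot be cancelled by terms coming from nearly orthogonal projections, however large those terms are in $\ell_2$.

\begin{lemma}\label{lem.orth}
Suppose that $N,\tau>0$, and that $p,p_1,\dots,p_k$ are projections with $N\|p_l\ast p\|_2^2\leq\tau^2$ for all $l$. Suppose also that $\|\Phi\|_2\leq2\sqrt N$ and $\|h_l\|_A\leq M$ for all $l$. Then
\begin{equation*}
\left\|\left(\Phi+\sum_{l=1}^kh_l\ast p_l\right)\ast p\right\|_A\geq\|\Phi\ast p\|_A-(kM+2\sqrt k)\sqrt\tau.
\end{equation*}
\end{lemma}

\begin{proof}
Let $d:=\sum_lp\ast p_l\ast p$, which is a sum of positive semidefinite terms. Let $q$ be the spectral projection of $d$ for the interval $(\tau,\infty)$, and put $q':=\delta_1-q$. Taking traces,
\begin{equation*}
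\tau\|q\|_2^2=\tau q(1_G)\leq d(1_G)=\sum_l\|p_l\ast p\|_2^2\leq k\tau^2/N.
\end{equation*}
Hence $\|\Phi\ast p\ast q\|_A\leq\|\Phi\|_2\|q\|_2\leq2\sqrt{k\tau}$. On the other hand,
\begin{equation*}
\|p_l\ast p\ast q'\|_{\mathrm{op}}^2=\|q'\ast p\ast p_l\ast p\ast q'\|_{\mathrm{op}}\leq\|q'\ast d\ast q'\|_{\mathrm{op}}\leq\tau,
\end{equation*}
so $\|h_l\ast p_l\ast p\ast q'\|_A\leq M\sqrt\tau$. Convolution on the right by $q'$ does not increase the algebra norm, so the left-hand side in the statement is at least
\begin{equation*}
\|\Phi\ast p\|_A-\|\Phi\ast p\ast q\|_A-\sum_l\|h_l\ast p_l\ast p\ast q'\|_A.
\end{equation*}
The result follows.
\end{proof}

\section{Overview and conditional proof}\label{sec.over}

We follow the plan of Green and Sanders \cite{GS1,GS2}, also used in \cite{San21,BGHJN}: find an average of translates of $f$ that is almost integer-valued, subtract it, and repeat. The norm falls each time, so there are $O(M^2)$ steps. Each subtraction can double the distance from the integers, and for this reason \cite{BGHJN} works with an accuracy of $\eta=\exp(-O(M^2))$. Accuracy $\eta$ costs $\eta^{-O(M^2)}$ cosets there, which accounts for the exponent $4$.

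We make do with $\eta=M^{-O(1)}$. To this end we keep two remainders, one with small algebra norm and one that is exactly integer-valued. We choose each subgroup to maximise a weighted sum of the logarithm of its size and the squared norm it captures. This makes the subgroups nearly orthogonal in the sense of (\ref{eqn.angle}), and as a result the discrepancies between the two remainders add up rather than doubling.

The outcome is a decomposition in which the number of cosets in each piece is controlled by the norm of that piece.

\begin{theorem}\label{thm.key}
Suppose that $M\geq2$, $\epsilon\in(0,\frac12]$, and $f:G\to\Z$ has $\|f\|_A\leq M$. Then there are subgroups $H_1,\dots,H_L\leq G$ and non-zero functions $g_1,\dots,g_L:G\to\Z$, with $g_j$ constant on left cosets of $H_j$, such that
\begin{equation*}
f=\sum_{j=1}^Lg_j,\qquad\sum_{j=1}^L\|g_j\|_A^2\leq\|f\|_A^2+\epsilon
\qquad\text{and}\qquad\frac{\|g_j\|_1}{|H_j|}\leq(M/\epsilon)^{O(\|g_j\|_A^2)}.
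\end{equation*}
\end{theorem}

The results in the introduction follow quickly.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Apply Theorem \ref{thm.key} with $2M$ in place of $M$ and $\epsilon=\frac12$. Let $z^{(j)}_W$ be the value of $g_j$ on $W\in G/H_j$. Since $\|g_j\|_A\geq\|g_j\|_\infty\geq1$, we have $L\leq M^2+\frac12$, and so $L\leq\lceil M^2\rceil$. Also
\begin{equation*}
1+\|z^{(j)}\|_{\ell_1(G/H_j)}=1+\|g_j\|_1/|H_j|\leq(2M)^{O(\|g_j\|_A^2)},
\end{equation*}
and it remains to multiply these bounds together.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.tree}]
We build the tree as in \cite[\S3]{San21}. Apply Theorem \ref{thm.main}, and let $R_j\leq\|z^{(j)}\|_{\ell_1(G/H_j)}$ be the size of the support of $z^{(j)}$. Test the input $x$ against these $R_j$ cosets in turn, stopping if one contains it. This has $R_j+1$ possible outcomes, and the outcome determines $z^{(j)}_{xH_j}$. Doing this for $j=1,\dots,L$ in succession gives a tree with $\prod_j(R_j+1)$ leaves, in which the leaf reached by $x$ determines $f(x)$. Leaves reached by no input are labelled $0$.
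\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.lg}]
Put $M:=\|1_A\|_{A(\Z/p\Z)}\geq1$. The only cosets in $\Z/p\Z$ are the points and the whole group, so by Theorem \ref{thm.main} the function $1_A$ is constant outside a set of size $\exp(O(M^2\log2M))$. That set contains $A$ or its complement, so $\log|A|=O(M^2\log2M)$. This rearranges to the stated bound.
\end{proof}

Theorem \ref{thm.key} rests on two propositions. The first finds a small product set from an approximation in $\ell_2$. It takes the place of the arithmetic connectivity used in \cite{GS2,San21}, which needs exponentially small errors. We prove it in \S\ref{sec.prod}.

\begin{proposition}\label{prop.prod}
Suppose that $M\geq2$, that $r:G\to\Z$ is non-zero with $\|r\|_\infty\leq M$, and that $\Phi$ has $\|\Phi\|_A\leq M$ and $\|\Phi-r\|_2\leq\frac12\|r\|_2$. Then there are non-empty $X,B\subset\supp r$ with $|XB^{-1}|\leq M^{O(1)}|X|$ and $|B|\geq M^{-O(1)}\|r\|_2^2$.
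\end{proposition}

The second turns a small product set into a subgroup, using only a uniform approximation. What matters is that the exponent in the loss is the squared norm \emph{captured by the subgroup}, which may be far smaller than $M^2$. We prove it in \S\ref{sec.sub}.

\begin{proposition}\label{prop.sub}
Suppose that $M,K\geq2$, that $F$ is $\frac18$-almost integer-valued with $\|F\|_A\leq M$, and that $X\subset\supp F_\Z$ and $B\subset G$ are non-empty with $|XB^{-1}|\leq K|X|$. Then there is $H\leq G$ such that
\begin{equation*}
E:=\|F\ast m_H\|_A^2\geq\frac9{16}\quad\text{and}\quad|H|\geq(KM)^{-O(E)}|B|.
\end{equation*}
\end{proposition}

Together they give the lemma that we iterate.

\begin{lemma}\label{lem.it}
There is an absolute $C>0$ with the following property. Suppose that $M\geq2$, $\eta\in(0,\frac12]$ and $\lambda\geq C\log(M/\eta)$. Suppose also that $r:G\to\Z$ is non-zero and that $F,\Phi:G\to\R$ satisfy
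\begin{equation*}
\|F\|_A\leq M,\quad\|F-r\|_\infty\leq\frac18,\quad\|\Phi\|_A\leq2M\quad\text{and}\quad\|\Phi-r\|_2\leq\frac12\|r\|_2.
\end{equation*}
Then there is $H\leq G$ with $E:=\|F\ast m_H\|_A^2\geq\frac9{16}$ such that
\begin{enumerate}
\item[(i)] $\log|H:H'|\geq\lambda\|F\ast m_{H'}-F\ast m_H\|_A^2$ for every $H'\leq H$;
\item[(ii)] $\|r\|_2^2\leq\exp(\lambda(E-\frac12))|H|$;
\item[(iii)] $r\ast m_H$ is $\eta$-almost integer-valued.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H\leq G$ write $E(H):=\|F\ast m_H\|_A^2$, and call $H$ \textbf{admissible} if $E(H)\geq\frac9{16}$. We have $F_\Z=r$ and $\|r\|_\infty\leq M+\frac18$. Apply Proposition \ref{prop.prod} with $2M$ in place of $M$, and then Proposition \ref{prop.sub}. Provided $C$ is large enough, this gives an admissible $H^\circ$ with
\begin{equation}\label{eqn.start}
\log|H^\circ|\geq\log\|r\|_2^2-\tfrac19\lambda E(H^\circ).
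\end{equation}
Let $H$ maximise $\log|H|+\lambda E(H)$ among admissible subgroups.

For (i), suppose that $H'\leq H$. Lemma \ref{lem.pyth}, applied to $F\ast m_{H'}$ and the projection $m_H$, gives
\begin{equation*}
E(H')\geq E(H)+\|F\ast m_{H'}-F\ast m_H\|_A^2.
\end{equation*}
In particular $H'$ is admissible, and (i) follows from the maximality of $H$.

For (ii), maximality and (\ref{eqn.start}) give
\begin{equation*}
\log|H|+\lambda E(H)\geq\log\|r\|_2^2+\tfrac89\lambda E(H^\circ)\geq\log\|r\|_2^2+\tfrac12\lambda.
\end{equation*}

For (iii), suppose that $r\ast m_H(x)$ is more than $\eta$ away from every integer. Let $c$ be an integer nearest to $F\ast m_H(x)$, so that $|c|\leq M+\frac12$, and define
\begin{equation*}
F':H\to\R;\ h\mapsto F(xh)-c.
\end{equation*}
This function is $\frac18$-almost integer-valued, and $\|F'\|_{A(H)}\leq3M$ by Lemma \ref{lem.fac}. Its rounding $h\mapsto r(xh)-c$ is bounded by $3M$, and the mean of the rounding exceeds $\eta$ in absolute value. Hence $X:=\supp F'_\Z$ has $|XH^{-1}|=|H|\leq3M\eta^{-1}|X|$.

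Apply Proposition \ref{prop.sub} in the group $H$ to $F'$, with $B=H$. Provided $C$ is large enough, we get $H'\leq H$ such that
\begin{equation*}
\alpha:=\|F'\ast m_{H'}\|_{A(H)}\geq\tfrac34\quad\text{and}\quad\log|H:H'|\leq\tfrac1{10}\lambda\alpha^2.
\end{equation*}
For $h\in H$ we have
\begin{equation*}
F'\ast m_{H'}(h)=(F\ast m_{H'}-F\ast m_H)(xh)+(F\ast m_H(x)-c),
\end{equation*}
and the last bracket is a constant of absolute value at most $\frac12$. By Lemma \ref{lem.fac} again,
\begin{equation*}
\|F\ast m_{H'}-F\ast m_H\|_A\geq\alpha-\tfrac12\geq\tfrac13\alpha.
\end{equation*}
Now (i) gives $\log|H:H'|\geq\frac19\lambda\alpha^2$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.key}]
Put
\begin{equation*}
n:=2M^2,\quad\eta:=\frac1{8n^2},\quad\lambda:=C'\log(M/\epsilon)\quad\text{and}\quad\tau:=\exp(-\lambda/8).
\end{equation*}
Here $C'$ is an absolute constant, large enough that $\lambda\geq C\log(M/\eta)$ for the constant $C$ of Lemma \ref{lem.it}, and that
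\begin{equation}\label{eqn.tau}
\tau\leq\epsilon(10n)^{-4}.
\end{equation}

\medskip\noindent\emph{The construction.} Start with $F_0:=r_0:=\Phi_0:=f$. At stage $j\geq1$ we stop if $r_{j-1}=0$. Otherwise we apply Lemma \ref{lem.it} to $r_{j-1}$, $F_{j-1}$ and $\Phi_{j-1}$ to get a subgroup $H_j$, and we put
\begin{align*}
p_j&:=m_{H_j},&E_j&:=\|F_{j-1}\ast p_j\|_A^2,&N_j&:=\|r_{j-1}\|_2^2,\\
F_j&:=F_{j-1}-F_{j-1}\ast p_j,&g_j&:=(r_{j-1}\ast p_j)_\Z,&r_j&:=r_{j-1}-g_j,
\end{align*}
and
\begin{equation*}
\Phi_j:=r_j-\sum_{i\leq j}r_j\ast p_i.
\end{equation*}
Thus $g_j$ and $r_j$ are integer-valued, $g_j=g_j\ast p_j$, and $\|g_j\|_2\leq2\sqrt{N_j}$. By Lemma \ref{lem.pyth},
\begin{equation}\label{eqn.energy}
\|F_j\|_A^2+\sum_{i\leq j}E_i\leq\|f\|_A^2.
\end{equation}
Since each $E_i\geq\frac9{16}$, stage $j$ can only be completed if $j\leq n$.

We shall show by induction on $j$ that
\begin{equation}\label{eqn.far}
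N_j\|p_i\ast p_j\|_2^2\leq\tau^2\quad\text{for all }1\leq i<j,
\end{equation}
and that
\begin{equation}\label{eqn.inv}
\|F_j-\Phi_j\|_A\leq2j^2\tau,\quad\|F_j-r_j\|_\infty\leq\frac18\quad\text{and}\quad\|\Phi_j-r_j\|_2\leq\frac12\|r_j\|_2.
\end{equation}
These are trivial for $j=0$. By (\ref{eqn.energy}) and (\ref{eqn.inv}), the hypotheses of Lemma \ref{lem.it} hold at stage $j+1$ whenever $r_j\neq0$. So suppose that stage $j\geq1$ has been carried out, and that (\ref{eqn.far}) and (\ref{eqn.inv}) hold at all earlier stages.

\medskip\noindent\emph{Proof of} (\ref{eqn.far}). We use downward induction on $i$. Fix $i<j$ and assume that $N_j\|p_l\ast p_j\|_2^2\leq\tau^2$ for $i<l<j$. We have
\begin{equation*}
F_i=F_{j-1}+\sum_{i<l<j}F_{l-1}\ast p_l.
\end{equation*}
By (\ref{eqn.inv}) at stage $j-1$ we also have $\|F_{j-1}-\Phi_{j-1}\|_A\leq2n^2\tau$ and $\|\Phi_{j-1}\|_2\leq2\sqrt{N_j}$. Replace $F_{j-1}$ by $\Phi_{j-1}$, apply Lemma \ref{lem.orth} with $p=p_j$, and change back. Using (\ref{eqn.tau}), this gives
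\begin{equation*}
\|F_i\ast p_j\|_A\geq\sqrt{E_j}-4n^2\tau-(nM+2\sqrt n)\sqrt\tau\geq\sqrt{E_j}-\frac1{8M}.
\end{equation*}
Since $\frac34\leq\sqrt{E_j}\leq M$, it follows that $\|F_i\ast p_j\|_A^2\geq E_j-\frac14$.

Now let $H':=H_i\cap H_j$. Then $F_{i-1}\ast m_{H'}-F_{i-1}\ast p_i=F_i\ast m_{H'}$ and $F_i\ast m_{H'}\ast p_j=F_i\ast p_j$. Lemma \ref{lem.it}(i) at stage $i$ therefore gives
\begin{equation*}
\log|H_i:H'|\geq\lambda\|F_i\ast m_{H'}\|_A^2\geq\lambda\|F_i\ast p_j\|_A^2\geq\lambda\left(E_j-\tfrac14\right).
\end{equation*}
By (\ref{eqn.angle}) and Lemma \ref{lem.it}(ii) at stage $j$,
\begin{equation*}
N_j\|p_i\ast p_j\|_2^2=\frac{N_j}{|H_j|}\cdot\frac1{|H_i:H'|}\leq\exp\left(\lambda\left(E_j-\tfrac12\right)-\lambda\left(E_j-\tfrac14\right)\right)=\tau^2.
\end{equation*}
This proves (\ref{eqn.far}).

\medskip\noindent\emph{Proof of} (\ref{eqn.inv}). For $i<l\leq j$ we have $g_l\ast p_i=g_l\ast p_l\ast p_i$. Hence (\ref{eqn.holder}) and (\ref{eqn.far}) at stage $l$ give
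\begin{equation}\label{eqn.small}
\|g_l\ast p_i\|_A\leq2\tau\quad\text{and}\quad\|r_{l-1}\ast p_i\ast p_l\|_A\leq\tau.
\end{equation}
Expanding the definitions and using $g_j\ast p_j=g_j$, we find that
\begin{equation*}
F_j-\Phi_j=(F_{j-1}-\Phi_{j-1})\ast(\delta_1-p_j)+\sum_{i<j}\left(r_{j-1}\ast p_i\ast p_j-g_j\ast p_i\right).
\end{equation*}
So $\|F_j-\Phi_j\|_A\leq2(j-1)^2\tau+3(j-1)\tau\leq2j^2\tau$, which is the first inequality in (\ref{eqn.inv}).

Next, for $i\leq j$ we have
\begin{equation*}
r_j\ast p_i=(r_{i-1}\ast p_i-g_i)-\sum_{i<l\leq j}g_l\ast p_i.
\end{equation*}
By Lemma \ref{lem.it}(iii) at stage $i$, together with (\ref{eqn.small}) and (\ref{eqn.tau}),
\begin{equation*}
\|r_j\ast p_i\|_\infty\leq\eta+2n\tau\leq2\eta.
\end{equation*}
Hence $\|F_j-r_j\|_\infty\leq2n^2\tau+2n\eta\leq\frac18$, which is the second inequality.

Since $r_j$ is integer-valued we have $\|r_j\|_1\leq\|r_j\|_2^2$, and so
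\begin{equation*}
\|r_j\ast p_i\|_2^2=\langle r_j\ast p_i,r_j\rangle\leq2\eta\|r_j\|_1\leq2\eta\|r_j\|_2^2.
\end{equation*}
Summing over $i$ gives $\|\Phi_j-r_j\|_2\leq n\sqrt{2\eta}\,\|r_j\|_2=\frac12\|r_j\|_2$. This is the third inequality, and the induction is complete.

\medskip\noindent\emph{Conclusion.} The construction must stop, so $r_L=0$ for some $L\leq n$. Then $f=\sum_{j=1}^Lg_j$, and more generally $r_j=\sum_{l>j}g_l$. By (\ref{eqn.small}) we have $\|r_j\ast p_i\|_A\leq2n\tau$ for $i\leq j$, and so (\ref{eqn.inv}) gives $\|F_j-r_j\|_A\leq4n^2\tau$ for $0\leq j\leq L$. Since
\begin{equation*}
g_j-F_{j-1}\ast p_j=(r_{j-1}-F_{j-1})-(r_j-F_j),
\end{equation*}
it follows that
\begin{equation*}
\left|\|g_j\|_A-\sqrt{E_j}\right|\leq8n^2\tau.
\end{equation*}
In particular $g_j\neq0$, so $\|g_j\|_A\geq1$ and $E_j\leq4\|g_j\|_A^2$. By (\ref{eqn.energy}) and (\ref{eqn.tau}),
\begin{equation*}
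\sum_{j=1}^L\|g_j\|_A^2\leq\sum_{j=1}^LE_j+24Mn^3\tau\leq\|f\|_A^2+\epsilon.
\end{equation*}
Finally $\|g_j\|_1\leq\|g_j\|_2^2\leq4N_j$, so Lemma \ref{lem.it}(ii) gives
\begin{equation*}
\frac{\|g_j\|_1}{|H_j|}\leq4\exp\left(\lambda\left(E_j-\tfrac12\right)\right)\leq\exp\left(4\lambda\|g_j\|_A^2\right),
\end{equation*}
which is the remaining bound.
\end{proof}

\section{Invariant subgroups}\label{sec.sub}

This section proves Proposition \ref{prop.sub}. We need a large set of translates that almost agree at every point. Such sets go back to the work of Malliaris and Shelah \cite{MS} on stable graphs. The lemma below and its proof are, in our notation, \cite[Proposition 5.3]{BGHJN}. That result develops an argument of Goh and Hatami \cite{GH}, and its quadratic exponent is credited there to Carenini.

\begin{lemma}\label{lem.good}
Suppose that $\phi$ is $\frac14$-almost integer-valued with $\|\phi\|_A=\alpha$, that $B\subset G$ is non-empty, and that $\theta\in(0,1)$. Then there are $S\subset B$ with $|S|\geq(\theta/2)^{16\alpha^2}|B|$ and $c:G\to\Z$ such that
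\begin{equation}\label{eqn.good}
|\{y\in S:\phi_\Z(xy)\neq c(x)\}|\leq\theta|S|\quad\text{for all }x\in G.
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi(xy)=\langle u_x,v_y\rangle$ as in Lemma \ref{lem.fac}. For non-empty $S\subset G$ let $z_S$ be the point of least norm in the convex hull of $\{v_y:y\in S\}$. Every $v$ in this hull satisfies
\begin{equation}\label{eqn.convex}
\|v\|_2^2\geq\|z_S\|_2^2+\|v-z_S\|_2^2.
\end{equation}

Start with $S=B$, and let $c(x)$ be an integer median of $y\mapsto\phi_\Z(xy)$ on $S$. Suppose that (\ref{eqn.good}) fails at some $x$. Then the value lies strictly on one side of the median for at least $\theta|S|/2$ elements $y\in S$. So there is an integer $k$ for which both
\begin{equation*}
S^-:=\{y\in S:\phi_\Z(xy)\leq k\}\quad\text{and}\quad S^+:=\{y\in S:\phi_\Z(xy)\geq k+1\}
\end{equation*}
have size at least $\theta|S|/2$. The functional $\langle u_x,\cdot\rangle$ is at most $k+\frac14$ on the hull belonging to $S^-$, and at least $k+\frac34$ on the hull belonging to $S^+$. One of these hulls is therefore at distance at least $\frac14$ from $z_S$.

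Replace $S$ by the corresponding set and repeat. By (\ref{eqn.convex}), each replacement increases $\|z_S\|_2^2$ by at least $\frac1{16}$. Since $\|z_S\|_2\leq\alpha$, there are at most $16\alpha^2$ replacements.
\end{proof}

Averaging over such a set $S$ lowers the norm unless most of its translates have the same rounding, as in \cite[Claim 5.2]{BGHJN}. The extra point below is that the small product set lets us translate the average back so that its rounding is almost unchanged on $X$. We can therefore keep averaging without the rounding becoming zero.

\begin{proposition*}[Proposition \ref{prop.sub}]
Suppose that $M,K\geq2$, that $F$ is $\frac18$-almost integer-valued with $\|F\|_A\leq M$, and that $X\subset\supp F_\Z$ and $B\subset G$ are non-empty with $|XB^{-1}|\leq K|X|$. Then there is $H\leq G$ such that
\begin{equation*}
E:=\|F\ast m_H\|_A^2\geq\frac9{16}\quad\text{and}\quad|H|\geq(KM)^{-O(E)}|B|.
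\end{equation*}
\end{proposition*}

\begin{proof}
Put $\kappa:=1/(256M^2)$ and $\theta:=\kappa/(3KM)$. For an integer $t\geq0$, say that $\phi$ has \textbf{level} $t$ if $\phi=F\ast\mu$ for some probability measure $\mu$ on $G$, and
\begin{enumerate}
\item[(a)] $\phi$ is $(\frac18+t\kappa)$-almost integer-valued;
\item[(b)] $\phi_\Z$ vanishes at no more than $t\kappa|X|$ points of $X$;
\item[(c)] $\|\phi\|_A^2\leq M^2-\frac t{16}$.
\end{enumerate}
The function $F$ has level $0$, and by (c) no level exceeds $16M^2$. Let $t$ be the largest level that occurs, so that $(t+1)\kappa\leq\frac18$, and let $\phi$ have level $t$. Put $w:=\phi_\Z$ and
\begin{equation*}
H_0:=\{h\in G:w(xh)=w(x)\text{ for all }x\in G\},
\end{equation*}
which is a subgroup. Since $w\ast m_{H_0}=w$, the function $\phi\ast m_{H_0}$ also has rounding $w$ and level $t$. We may therefore assume that $\phi=\phi\ast m_{H_0}$. By (b) we have $w\neq0$, so (a) gives $\alpha:=\|\phi\|_A\geq\|\phi\|_\infty\geq\frac34$.

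Apply Lemma \ref{lem.good} to $\phi$, $B$ and $\theta$ to get $S$ and $c$. We claim that
\begin{equation}\label{eqn.claim}
|S|\leq2|H_0|.
\end{equation}
Suppose not. We shall produce a function of level $t+1$ by translating
\begin{equation*}
\psi(x):=\phi\ast m_{S^{-1}}(x)=\E_{y\in S}\phi(xy).
\end{equation*}

First, $|w|\leq M+\frac14$, and each $c(x)$ is a value of $w$. So (\ref{eqn.good}) gives
\begin{equation*}
\|\psi-c\|_\infty\leq\tfrac18+t\kappa+3M\theta\leq\tfrac18+(t+1)\kappa.
\end{equation*}
Thus $\psi$ satisfies (a) with $t+1$ in place of $t$, and $\psi_\Z=c$.

Secondly, write $\phi(xy)=\langle u_x,v_y\rangle$ as in Lemma \ref{lem.fac}. If $y'\notin yH_0$ then $w(xy)\neq w(xy')$ for some $x$, and so
\begin{equation*}
\|v_y-v_{y'}\|_2\geq|\phi(xy)-\phi(xy')|\geq\tfrac12.
\end{equation*}
Since $|S|>2|H_0|$, this applies to at least half of the pairs $(y,y')\in S^2$. Hence
\begin{equation*}
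\|\psi\|_A^2\leq\|\E_{y\in S}v_y\|_2^2=\alpha^2-\tfrac12\E_{y,y'\in S}\|v_y-v_{y'}\|_2^2\leq\alpha^2-\tfrac1{16}.
\end{equation*}
Thus $\psi$ satisfies (c) with $t+1$ in place of $t$.

Thirdly, substituting $x=zy^{-1}$ and using (\ref{eqn.good}),
\begin{align*}
|\{(z,y)\in X\times S:c(zy^{-1})\neq w(z)\}|&\leq\sum_{x\in XB^{-1}}|\{y\in S:c(x)\neq w(xy)\}|\\
&\leq K\theta|X||S|.
\end{align*}
So there is $y_0\in S$ such that $c(zy_0^{-1})=w(z)$ for all but at most $\kappa|X|$ points $z\in X$. The function $z\mapsto\psi(zy_0^{-1})$ equals $\phi\ast m_{S^{-1}y_0}$, so it is the convolution of $F$ with a probability measure. It satisfies (a), (b) and (c) with $t+1$ in place of $t$. This contradicts the choice of $t$ and proves (\ref{eqn.claim}).

It follows that
\begin{equation*}
|H_0|\geq\tfrac12(\theta/2)^{16\alpha^2}|B|\geq(KM)^{-O(\alpha^2)}|B|.
\end{equation*}
It remains to find a conjugate of $H_0$ that captures enough of $F$. Writing $\phi=F\ast\mu$, we have
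\begin{equation*}
\phi=F\ast\mu\ast m_{H_0}=\sum_{y\in G}\mu(y)\,F\ast m_{yH_0y^{-1}}\ast\delta_y.
\end{equation*}
By the triangle inequality, some $H=yH_0y^{-1}$ has $\|F\ast m_H\|_A\geq\alpha$. This subgroup has $E\geq\alpha^2\geq\frac9{16}$ and $|H|=|H_0|$, as required.
\end{proof}

\section{Small product sets}\label{sec.prod}

It remains to prove Proposition \ref{prop.prod}. We use the non-commutative Balog--Szemer\'edi--Gowers theorem of Tao \cite[\S5]{Tao}, applied to the pair $A$, $A^{-1}$.

\begin{lemma}\label{lem.bsg}
Suppose that $K\geq2$ and that $A\subset G$ is non-empty with $\|1_A\ast1_{A^{-1}}\|_2^2\geq|A|^3/K$. Then there are $X,B\subset A$ with $|X|,|B|\geq K^{-O(1)}|A|$ and $|XB^{-1}|\leq K^{O(1)}|A|$.
\end{lemma}

It is standard that an indicator function with small algebra norm has large energy. The same interpolation works for an integer-valued function that is only close in $\ell_2$ to a function of small norm.

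\begin{proposition*}[Proposition \ref{prop.prod}]
Suppose that $M\geq2$, that $r:G\to\Z$ is non-zero with $\|r\|_\infty\leq M$, and that $\Phi$ has $\|\Phi\|_A\leq M$ and $\|\Phi-r\|_2\leq\frac12\|r\|_2$. Then there are non-empty $X,B\subset\supp r$ with $|XB^{-1}|\leq M^{O(1)}|X|$ and $|B|\geq M^{-O(1)}\|r\|_2^2$.
\end{proposition*}

\begin{proof}
Put $N:=\|r\|_2^2$ and $A:=\supp r$, so that $|A|\leq N\leq M^2|A|$. The hypothesis gives $\langle\Phi,r\rangle\geq\frac12N$ and $\|\Phi\|_2^2\leq\frac94N$. By H\"older's inequality and log-convexity of the Schatten norms,
\begin{equation*}
\left(\frac N2\right)^4\leq\|\Phi\|_{S_{4/3}}^4\|r\|_{S_4}^4\leq\|\Phi\|_A^2\|\Phi\|_2^2\|r\ast\wt r\|_2^2\leq\frac94M^2N\|r\ast\wt r\|_2^2.
\end{equation*}
Since $|r\ast\wt r|\leq M^2(1_A\ast1_{A^{-1}})$ pointwise, we conclude that
\begin{equation*}
\|1_A\ast1_{A^{-1}}\|_2^2\geq\frac{N^3}{36M^6}\geq\frac{|A|^3}{36M^6}.
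\end{equation*}
Lemma \ref{lem.bsg} now gives $X$ and $B$ with the required properties.
\end{proof}

\begin{thebibliography}{BGHJN26}

\bibitem[BGHJN26]{BGHJN}
C.~Beke, M.~K.~Goh, H.~Hatami, S.~Jaffe and D.~Naylor, A characterization of idempotent Schur multipliers, arXiv:2607.14316, 2026.

\bibitem[Coh60]{Coh}
P.~J.~Cohen, On a conjecture of Littlewood and idempotent measures, \emph{Amer. J. Math.} 82 (1960), 191--212.

\bibitem[GH25]{GH}
M.~K.~Goh and H.~Hatami, Block complexity and idempotent Schur multipliers, \emph{Int. Math. Res. Not.} (2025).

\bibitem[GK09]{GK}
B.~Green and S.~V.~Konyagin, On the Littlewood problem modulo a prime, \emph{Canad. J. Math.} 61 (2009), 141--164.

\bibitem[GS08a]{GS1}
B.~Green and T.~Sanders, Boolean functions with small spectral norm, \emph{Geom. Funct. Anal.} 18 (2008), 144--162.

\bibitem[GS08b]{GS2}
B.~Green and T.~Sanders, A quantitative version of the idempotent theorem in harmonic analysis, \emph{Ann. of Math.} 168 (2008), 1025--1054.

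\bibitem[Hos86]{Hos}
B.~Host, Le th\'eor\`eme des idempotents dans $B(G)$, \emph{Bull. Soc. Math. France} 114 (1986), 215--223.

\bibitem[KM93]{KM}
E.~Kushilevitz and Y.~Mansour, Learning decision trees using the Fourier spectrum, \emph{SIAM J. Comput.} 22 (1993), 1331--1348.

\bibitem[KS15]{KS}
S.~V.~Konyagin and I.~D.~Shkredov, A quantitative version of the Beurling--Helson theorem, \emph{Funct. Anal. Appl.} 49 (2015), 110--121.

\bibitem[MS14]{MS}
M.~Malliaris and S.~Shelah, Regularity lemmas for stable graphs, \emph{Trans. Amer. Math. Soc.} 366 (2014), 1551--1585.

\bibitem[San07]{San07}
T.~Sanders, The Littlewood--Gowers problem, \emph{J. Anal. Math.} 101 (2007), 123--162.

\bibitem[San11]{San11}
T.~Sanders, A quantitative version of the non-abelian idempotent theorem, \emph{Geom. Funct. Anal.} 21 (2011), 141--221.

\bibitem[San19]{San19}
T.~Sanders, Boolean functions with small spectral norm, revisited, \emph{Math. Proc. Cambridge Philos. Soc.} 167 (2019), 335--344.

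\bibitem[San20]{San20}
T.~Sanders, Bounds in Cohen's idempotent theorem, \emph{J. Fourier Anal. Appl.} 26 (2020).

\bibitem[San21]{San21}
T.~Sanders, Coset decision trees and the Fourier algebra, \emph{J. Anal. Math.} 144 (2021), 227--259. Revised version on arXiv.

\bibitem[San26]{San26}
T.~Sanders, The quantitative Beurling--Helson theorem, arXiv:2604.07324, 2026.

\bibitem[STV17]{STV}
A.~Shpilka, A.~Tal and B.~L.~Volk, On the structure of Boolean functions with small spectral norm, \emph{Comput. Complexity} 26 (2017), 229--273.

\bibitem[Tao08]{Tao}
T.~Tao, Product set estimates for non-commutative groups, \emph{Combinatorica} 28 (2008), 547--594.

\end{thebibliography}

\end{document}
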